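\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\title{Cumulants of the singular series and primes in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Montgomery and Soundararajan showed that the sums $R_k(h)$ of the centered singular series behave like Gaussian moments, up to an error $O(h^{k/2-1/(7k)+\eps})$. We prove that the associated $k$th cumulant is $O(h^{k/3+\eps})$ for every $k\ge3$, and that the fourth is $O(h^{1+\eps})$. For even $k$ the Gaussian approximation with variance $R_2(h)$ therefore has error $O(h^{k/2-1+\eps})$, and this exponent is best possible for all but at most one even $k\ge4$. We obtain corresponding improvements for the moments of reduced residues and, on the Hardy--Littlewood conjecture, of primes in short intervals.
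\end{abstract}

\maketitle

\section{Introduction}

In Cram\'er's model \cite{Cr} the integers are declared prime independently of one another. The conjecture of Hardy \& Littlewood \cite{HL} corrects this by allowing for congruence conditions. It asserts that, for a finite set $\cD$ of integers,
\begin{equation}\label{HL}
\sum_{n\le x}\prod_{d\in\cD}\Lambda(n+d)=(\fS(\cD)+o(1))x,\qquad
\fS(\cD)=\prod_p\Big(1-\frac1p\Big)^{-|\cD|}\Big(1-\frac{\nu_p(\cD)}p\Big),
\end{equation}
where $\nu_p(\cD)$ counts the classes modulo $p$ that $\cD$ meets. Gallagher \cite{Ga} showed that $\fS$ has mean value $1$, so that on intervals of logarithmic length the two predictions agree. To treat longer intervals, Montgomery \& Soundararajan \cite{MS} introduced
\[
\fS_0(\cD)=\sum_{\mathcal I\subseteq\cD}(-1)^{|\cD\setminus\mathcal I|}\fS(\mathcal I),\qquad
R_k(h)=\sum_{\substack{1\le d_1,\dots,d_k\le h\\ d_i\text{ distinct}}}\fS_0(\{d_1,\dots,d_k\}),
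\]
and proved that
\begin{equation}\label{MS}
R_k(h)=\mu_k(-h\log h+Ah)^{k/2}+O\big(h^{k/2-1/(7k)+\eps}\big).
\end{equation}
Here $A=2-\gamma-\log2\pi$, while $\mu_k=1\cdot3\cdots(k-1)$ for even $k$ and $\mu_k=0$ for odd $k$. From this and a strong form of \eqref{HL} they deduced that primes in short intervals have Gaussian moments.

Later work on the error in \eqref{MS} has concentrated on odd $k$. Kuperberg \cite{Ku} proved that $R_3(h)\ll h(\log h)^5$. Bloom \& Kuperberg \cite{BK} proved that $R_k(h)\ll h^{(k-1)/2}(\log h)^{O(1)}$ for all odd $k$, and de la Bret\`eche \cite{dlB} proved that
\begin{equation}\label{R3}
R_3(h)\sim c\,h(\log h)^2
\end{equation}
with an explicit $c>0$. For even $k\ge4$ we know of no improvement of \eqref{MS} in the literature.

In this paper we estimate cumulants rather than moments, and save a power of $h$ that grows linearly with $k$. The cumulants $\kappa_k$ of a sequence $m_0=1,m_1,m_2,\dots$ are defined by the formal identity $\sum m_kt^k/k!=\exp\sum\kappa_kt^k/k!$. Equivalently,
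\begin{equation}\label{part}
m_k=\sum_\pi\prod_{B\in\pi}\kappa_{|B|},
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,k\}$. Our exponents are
\[
\theta_2=\theta_3=\theta_4=1,\qquad\theta_5=\frac32,\qquad\theta_6=\frac{27}{14},\qquad\theta_k=\frac k3\quad(k\ge7).
\]
We put $\mu_k^*=\binom k3\mu_{k-3}$ for odd $k\ge3$, and $\mu_k^*=0$ for even $k$. Terms with coefficient zero are to be omitted. Throughout, $h\ge2$ is an integer, and implied constants may depend on $k$ and $\eps$.

We start with reduced residues. Let $\lambda=q/\phi(q)$, let $\cN(v)$ be the number of $d\in\{1,\dots,h\}$ with $(v+d,q)=1$, and put
\[
V_k(q;h)=\frac1q\sum_{v=1}^q(\lambda\cN(v)-h)^k.
\]
Refining work of Montgomery \& Vaughan \cite{MV}, Theorem 1 of \cite{MS} gives $V_k=\mu_kV_2^{k/2}+O(h^{k/2-1/(7k)}\lambda^{2^k+k/2})$. Let $K_k(q;h)$ denote the cumulants of the sequence $V_k(q;h)$.

\begin{theorem}
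For each $k\ge2$, uniformly in $q$ and $h$, we have $K_k(q;h)\ll h^{\theta_k+\eps}\lambda^{k-1}$. Consequently
\begin{equation}\label{T1}
V_k(q;h)=\mu_kV_2(q;h)^{k/2}+\mu_k^*V_3(q;h)V_2(q;h)^{(k-3)/2}+O\big(h^{k/2-1+\eps}\lambda^{k-1}\big).
\end{equation}
\end{theorem}

Now let $C_k(h)$ denote the cumulants of the sequence $R_k(h)$. Thus $C_1=0$, $C_2=R_2$, $C_3=R_3$ and $C_4=R_4-3R_2^2$. Our main result is unconditional.

\begin{theorem}
For each $k\ge2$ we have $C_k(h)\ll h^{\theta_k+\eps}$, and
\begin{equation}\label{T2}
R_k(h)=\mu_kR_2(h)^{k/2}+\mu_k^*R_3(h)R_2(h)^{(k-3)/2}+O\big(h^{k/2-1+\eps}\big).
\end{equation}
For every even $k\ge4$, with at most one exception, the error term here is $\Omega(h^{k/2-1}(\log h)^{k/2+1})$. More generally, for any integer $J\ge7$,
\begin{equation}\label{T2J}
R_k(h)=\sum_{\substack{\pi\\ 2\le|B|<J\text{ for all }B\in\pi}}\ \prod_{B\in\pi}C_{|B|}(h)+O\big(h^{k/2-J/6+\eps}\big).
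\end{equation}
\end{theorem}

By \eqref{T2J}, finitely many of the $R_j$ determine all the $R_k$ to within any prescribed power saving. For odd $k$, \eqref{R3} and \eqref{T2} give the asymptotic formula predicted in \cite{dlB}. For even $k$ we can identify the error term in \eqref{MS}. Put $\Delta(h)=R_2(h)+h\log h-Ah$.

\begin{corollary}
If $k\ge2$ is even, then
\[
R_k(h)-\mu_k(-h\log h+Ah)^{k/2}=\tfrac k2\mu_k(-h\log h+Ah)^{k/2-1}\Delta(h)+O\big(h^{k/2-1+\eps}\big).
\]
As $h\to\infty$, the left side is
\[
O\big(h^{(k-1)/2}\exp(-c_0(\log h)^{3/5}(\log\log h)^{-1/5})\big)
\qquad\text{and}\qquad
\Omega_\pm\big(h^{k/2-3/4}(\log h)^{k/2-1}\big),
\]
where $c_0>0$ is a constant. On the Riemann Hypothesis it is $O(h^{k/2-7/12+\eps})$.
\end{corollary}

Thus for every even $k$ the problem of the true error term in \eqref{MS} is equivalent to the classical case $k=2$.

We turn to the moments $M_K(N;H)=\sum_{n=1}^N(\psi(n+H)-\psi(n)-H)^K$. Put
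\begin{equation}\label{k23}
\kappa_2(L)=H(L-1)+R_2(H),\qquad\kappa_3(L)=H(L-1)(L-2)+3(L-2)R_2(H)+R_3(H).
\end{equation}

\begin{theorem}
Fix $K\ge2$, and let $\log N\le H\le N^{1/K}$. Suppose that, for every $\eps>0$,
\begin{equation}\label{hyp}
\sum_{n\le x}\prod_{d\in\cD}\Lambda(n+d)=\fS(\cD)x+O(N^{1/2+\eps})
\end{equation}
uniformly for $0\le x\le N$ and $\cD\subseteq\{1,\dots,H\}$ with $1\le|\cD|\le K$. Then
\begin{align*}
M_K(N;H)={}&\int_1^N\Big(\mu_K\kappa_2(\log x)^{K/2}+\mu_K^*\kappa_3(\log x)\kappa_2(\log x)^{(K-3)/2}\Big)\,dx\\
&+O\Big(N(H\log N)^{K/2}\,\frac{\log N+H^\eps}H+H^KN^{1/2+\eps}\Big).
\end{align*}
\end{theorem}

The hypothesis and the range are those of \cite[Theorem 3]{MS}, where the first error term has relative size $(H/\log N)^{-1/(8K)}$. The term $(\log N)/H$ above cannot be improved (see \S3). The main term in \cite{MS} has $H(\log(x/H)+A-1)$ in place of $\kappa_2(\log x)$. The two differ by $\Delta(H)\ll H^{1/2}$, so for even $K$ that form holds with the relative error $(\log N)/H+H^{-1/2}/\log N$.

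We expect more than we have proved.

\begin{conjecture}
For each $k\ge2$ we have $C_k(h)\ll h^{1+\eps}$.
\end{conjecture}

Theorem 2 establishes this for $k\le4$, the case $k=4$ being new. We do not prove it for any $k\ge5$, and in \S4 we describe the obstacle.

The proofs rest on bounds for the solutions of $\alpha_1+\dots+\alpha_k=0$ in $\mathbb Q/\mathbb Z$ that have no vanishing subsum. Like Bloom \& Kuperberg \cite{BK}, we use relative greatest common divisors and the spacing of Farey fractions, and Lemma 2 is a weighted form of their argument for three fractions. Where they choose an extremal bipartition of the indices, we either merge two fractions or reveal all the fractions in a random order. Random orders are used in a similar way for threshold processes on graphs in \cite{ABW,Re}. For $k=4$ we adapt Heath-Brown's treatment of Cayley's cubic surface \cite{HB2}.

\section{Proof of Theorem 1}

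Fix $k$ and $\eps$. We write $f\lesssim g$ to mean $f\ll h^{O_k(\eps)}g$. Since $V_k(q;h)$ depends only on the set of primes dividing $q$, we take $q$ to be squarefree. Until the last step of the proof we also suppose that
\begin{equation}\label{smooth}
p\mid q\ \Longrightarrow\ p\le h^{k+1}.
\end{equation}
Then $\lambda\ll\log h$.

Let $\cA$ be the set of nonzero elements of $q^{-1}\mathbb Z/\mathbb Z$. For $\alpha\in\cA$ let $r(\alpha)$ be its denominator, and put
\[
F(\alpha)=\min(h,\|\alpha\|^{-1}),\qquad W(\alpha)=F(\alpha)/r(\alpha)\le1.
\]
Each $\alpha$ is uniquely a sum of fractions whose denominators are the primes dividing $r(\alpha)$. We call these its components. If a subset of $\cA$ is $\delta$-spaced, $0<\delta\le1$, then at most two of its points have $\|\alpha\|<\delta$, and the others satisfy
\begin{equation}\label{space}
\sum F(\alpha)\ll\delta^{-1}\int_0^{1/2}\min(h,1/t)\,dt\ll\delta^{-1}\log h.
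\end{equation}

Let $2\le n\le k$. The \emph{weight} of a tuple $(\alpha_1,\dots,\alpha_n)\in\cA^n$ is $\prod W(\alpha_i)$. Write $\alpha_S=\sum_{i\in S}\alpha_i$. The tuple is \emph{balanced} if its sum is zero, and \emph{irreducible} if in addition $\alpha_S\ne0$ for all nonempty proper subsets $S$ of the indices. Let $T_n$ be the total weight of the irreducible $n$-tuples.

For a balanced tuple put $r_i=r(\alpha_i)$ and $r=[r_1,\dots,r_n]$. If $p\mid r$, then the set $I(p)=\{i:p\mid r_i\}$ has at least two elements. For $|I|\ge2$ let $g_I$ be the product of the primes with $I(p)=I$. The $g_I$ are pairwise coprime, and $r_i=\prod_{I\ni i}g_I$. We write $g_{ij}$ for $g_{\{i,j\}}$. A balanced tuple is \emph{tame} if $\omega(r)\le\eps\log h$ and $\log r\le k(\log h)^2$.

\begin{lemma}
The balanced $n$-tuples that are not tame have total weight $\lesssim1$.
\end{lemma}

\begin{proof}
Put $f(r)=e^{k\omega(r)/\eps}r^{1/\log h}$. For a tuple that is not tame we have $\prod F(\alpha_i)\le h^k\le f(r)$. The components at $p$ sum to zero, so if $I(p)=I$ there are at most $p^{|I|-1}$ choices for them. Hence the weight in question is at most
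\[
\sum_{\text{balanced}}\frac{f(r)}{r_1\cdots r_n}\le\prod_{p\mid q}\Big(1+\frac{2^kf(p)}p\Big).
\]
By \eqref{smooth} we have $f(p)\ll1$, and the product is bounded by a power of $\log 2h$.
\end{proof}

\begin{lemma}
Let $\beta\in\cA$ and $Y\ge1$. The pairs $(\alpha,\alpha')\in\cA^2$ for which $\alpha+\alpha'=\beta$ and $(\alpha,\alpha',-\beta)$ is tame have total weight $\lesssim1$. Those that also satisfy
\begin{equation}\label{Ycond}
\max(F(\alpha),F(\alpha'))\le Y\,\frac{r(\alpha)r(\alpha')}{r(\beta)}
\end{equation}
have total weight $\lesssim YW(\beta)$.
\end{lemma}

\begin{proof}
By symmetry we may suppose that $F(\alpha)\ge F(\alpha')$. Since $1/F(\beta)\le1/F(\alpha)+1/F(\alpha')$, we then have $F(\alpha')\le2F(\beta)$. Write
\[
r(\beta)=s_1s_2s,\qquad r(\alpha)=s_1sg,\qquad r(\alpha')=s_2sg,
\]
with $s_1,s_2,s,g$ pairwise coprime. Then $r(\alpha)r(\alpha')/r(\beta)=sg^2$, and so
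\begin{equation}\label{pair}
W(\alpha)W(\alpha')\le2W(\beta)\frac{F(\alpha)}{sg^2}.
\end{equation}
Fix $s_1,s_2,s$ and a dyadic range $G\le g<2G$. By tameness there are $\lesssim1$ choices. At the primes dividing $s_1$ the components of $\alpha$ are those of $\beta$, so $\alpha$ is a fixed fraction plus a fraction with denominator $sg$. The possible $\alpha$ are therefore $(4sG^2)^{-1}$-spaced. By \eqref{space} and \eqref{pair}, all but two of them contribute $\ll W(\beta)\log h$ in total. Each of the other two contributes at most $1$, and at most $2YW(\beta)$ if \eqref{Ycond} holds.
\end{proof}

We apply this as follows. For a balanced tuple and $i\ne j$ put
\[
\ell_{ij}=g_{ij}\cdot(r_i,r_j)=g_{ij}^2\prod_{\substack{I\ni i,j\\|I|\ge3}}g_I.
\]
The primes dividing $g_{ij}$ cancel from the denominator of $\alpha_i+\alpha_j$, so $r_ir_j/r(\alpha_i+\alpha_j)\ge\ell_{ij}$. Call the tuple \emph{$Y$-mergeable} if $\max(F(\alpha_i),F(\alpha_j))\le Y\ell_{ij}$ for some $i\ne j$. If $n\ge3$, replacing two entries of an irreducible $n$-tuple by their sum gives an irreducible $(n-1)$-tuple. Thus by Lemma 2,
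\begin{equation}\label{merge}
\text{the tame, irreducible, $Y$-mergeable $n$-tuples have total weight}\ \lesssim YT_{n-1}.
\end{equation}

\begin{lemma}
We have $T_2\lesssim h$, and $T_n\lesssim1+h^{1-2/(n-1)}T_{n-1}$ for $n\ge3$. In particular $T_3\lesssim h$.
\end{lemma}

\begin{proof}
Since $\sum_{0<a<r}F(a/r)^2\ll rh$, we have $T_2\ll h\sum_{r\mid q}1/r\le h\lambda$. For $n\ge3$, choose $i$ with $F(\alpha_i)$ maximal. Then $\prod_{j\ne i}\ell_{ij}\ge r_i^2\ge F(\alpha_i)^2$, so $\ell_{ij}\ge F(\alpha_i)^{2/(n-1)}$ for some $j$. Thus every balanced tuple is $h^{1-2/(n-1)}$-mergeable, and we apply \eqref{merge} and Lemma 1.
\end{proof}

The next lemma handles tuples in which no two denominators share a large factor.

\begin{lemma}
Let $0\le x\le1$. The tame balanced $n$-tuples with $\ell_{ij}\le h^x$ for all $i\ne j$ have total weight $\lesssim h^{n(2+x)/8}$.
\end{lemma}

\begin{proof}
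By tameness we may restrict to one of $\lesssim1$ classes $h^{w_I}\le g_I<2h^{w_I}$, where the $h^{w_I}$ are powers of $2$ and $w_I\ge0$. If the class is not empty, then
\begin{equation}\label{light}
2w_{\{i,j\}}+\sum_{\substack{I\ni i,j\\|I|\ge3}}w_I\le x\qquad(i\ne j).
\end{equation}
Put $c_j=\sum_{I\ni j}w_I$ and $t_j=\min(1,c_j)$. Then $h^{c_j}\le r_j\ll h^{c_j}$ and $F(\alpha_j)\ll h^{t_j}$.

Take any linear order on $\{1,\dots,n\}$. For $j\in I$, let $\xi_I(j)$ be $1$ if $j$ is the first element of $I$, $-1$ if it is the last, and $0$ otherwise. Put
\[
Z_j=\sum_{I\ni j}w_I\xi_I(j),\qquad D_j=h^{c_j+Z_j}\ge1.
\]
Since $\sum_jZ_j=0$, the weight of a tuple in the class is at most $\prod_jF(\alpha_j)/D_j$.

We sum over the entries in the chosen order. At step $j$ we specify $\alpha_j$, together with the set $I(p)$ for each prime $p\mid r_j$ that has not occurred earlier. Given $\alpha_j$, tameness leaves $\lesssim1$ choices for these sets. Before step $j$ we therefore know $g_I$ for every $I$ whose first element precedes $j$. We also know the component of $\alpha_j$ at each $p$ for which $j$ is last in $I(p)$, because the components at $p$ sum to zero. So $\alpha_j$ is a known fraction plus a fraction with denominator $sg$, where
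\[
s=\prod_{\substack{I\ni j\\ \xi_I(j)=0}}g_I\quad\text{is known, and}\qquad g=\prod_{\substack{I\ni j\\ \xi_I(j)=1}}g_I.
\]
Two distinct candidates for $\alpha_j$, with values $g$ and $g'$, differ by at least $1/(sgg')\gg1/D_j$. By \eqref{space}, step $j$ contributes a factor $\lesssim1+h^{t_j}/D_j$. Hence the class has weight
\begin{equation}\label{order}
\lesssim h^{\sum_j(t_j-c_j-Z_j)_+},
\end{equation}
where $y_+=\max(y,0)$.

Now choose the order uniformly at random. We claim that
\begin{equation}\label{EZ}
\mathbb E|Z_j|\le\frac{c_j}2+\frac x4.
\end{equation}
If $|I|\ge4$, then $\mathbb E|\xi_I(j)|=2/|I|\le1/2$. For the smaller sets, let $\sigma_i=1$ if $i$ follows $j$ and $\sigma_i=-1$ if $i$ precedes $j$. Then $\xi_{\{j,i\}}(j)=\sigma_i$ and $\xi_{\{j,i,l\}}(j)=(\sigma_i+\sigma_l)/2$. Thus the sets with $|I|\le3$ contribute $\sum_{i\ne j}a_i\sigma_i$ to $Z_j$, where
\[
0\le a_i\le x/2,\qquad\sum_{i\ne j}a_i=\sum_{\substack{I\ni j\\|I|\le3}}w_I,
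\]
the upper bound coming from \eqref{light}. Among any $m$ indices other than $j$, the number that follow $j$ is uniformly distributed on $\{0,\dots,m\}$. So the sum of their $\sigma_i$ has mean modulus $(m+1)^{-1}\sum_{l=0}^m|m-2l|\le(m+1)/2$. It follows that
\[
\mathbb E\Big|\sum_ia_i\sigma_i\Big|\le\int_0^{x/2}\mathbb E\Big|\sum_{i:\,a_i>y}\sigma_i\Big|\,dy\le\frac12\sum_ia_i+\frac x4,
\]
and this proves \eqref{EZ}.

If $c_j=0$, the $j$th term of the exponent in \eqref{order} vanishes. Otherwise put $\rho=t_j/c_j\le1$. Since $c_j+Z_j\ge0$, we have $t_j-c_j-Z_j\le t_j-\rho(c_j+Z_j)=-\rho Z_j$. Reversing the order changes the sign of $Z_j$, so
\[
\mathbb E(t_j-c_j-Z_j)_+\le\frac\rho2\,\mathbb E|Z_j|\le\frac14+\frac x8.
\]
Hence for some order the exponent in \eqref{order} is at most $n(2+x)/8$.
\end{proof}

For $n=4$ we need a further count. The two arguments in its proof are those of Heath-Brown \cite{HB2}, applied here to boxes of arbitrary shape. We use the following result \cite[Lemma 3]{HB1}. If $(v_1,v_2,v_3)\in\mathbb Z^3$ is primitive, then the number of primitive integer vectors with $\sum v_ix_i=0$ and $|x_i|\le X_i$ is
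\begin{equation}\label{tern}
\ll1+\frac{X_1X_2X_3}{\max_i|v_i|X_i}.
\end{equation}
In the next two lemmas $\{i,j,l,m\}=\{1,2,3,4\}$.

\begin{lemma}
Let $U_i\ge1$ and $G_{ij}=G_{ji}\ge1$ be given. Put
\[
U=\prod_iU_i,\qquad G=\prod_{i<j}G_{ij},\qquad N_i=U_iG_{jl}G_{jm}G_{lm},\qquad N_0=\min_{1\le i\le4}N_i.
\]
Consider integers $u_i$ and $g_{ij}=g_{ji}$ with $U_i\le|u_i|<4U_i$ and $G_{ij}\le g_{ij}<2G_{ij}$, such that the six $g_{ij}$ are pairwise coprime and $(u_i,g_{ij})=1$. Put $n_i=u_ig_{jl}g_{jm}g_{lm}$. The number of choices for which $n_1+n_2+n_3+n_4=0$ and no $n_i+n_j$ vanishes is $\ll(UG)^{1+\eps}/N_0$.
\end{lemma}

\begin{proof}
We have $g_{34}\mid n_1+n_2$ and $g_{12}\mid n_3+n_4$. Hence $n_1+n_2=bg_{12}g_{34}$ for an integer $b\ne0$, and
\begin{align}
u_1g_{23}g_{24}+u_2g_{13}g_{14}&=bg_{12},\label{b1}\\
u_3g_{14}g_{24}+u_4g_{13}g_{23}&=-bg_{34}.\label{b2}
\end{align}
Similarly $n_1+n_3=b'g_{13}g_{24}$ with $b'\ne0$. Since $(n_1+n_2)(n_1+n_3)=n_2n_3-n_1n_4$,
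\begin{equation}\label{b3}
bb'=u_2u_3g_{14}^2-u_1u_4g_{23}^2.
\end{equation}

For a first count, choose $u_1,u_2,g_{13},g_{14},g_{23},g_{24}$, in $O(N_1N_2/G_{34}^2)$ ways. By \eqref{b1} and the divisor bound there are $O((UG)^\eps)$ choices for $b$ and $g_{12}$. Then $(u_3,u_4,g_{34})$ is a primitive solution of \eqref{b2}, whose coefficient vector is primitive. By \eqref{tern} it has $O(1+U_3U_4G_{12}G_{34}/N_3)$ possible values. The total is
\begin{equation}\label{c1}
\ll(UG)^\eps\Big(\frac{N_1N_2}{G_{34}^2}+\frac{UG}{N_0}\Big).
\end{equation}

For a second count, choose $u_1,\dots,u_4,g_{14},g_{23}$. By \eqref{b3} there are $O((UG)^\eps)$ choices for $b$. Then $(g_{24},g_{13},g_{12})$ is a primitive solution of \eqref{b1}, and the greatest common divisor of the coefficients is at most $d=(u_1g_{23},u_2g_{14})$. By \eqref{tern} there are $O(1+dG_{12}G_{13}G_{24}G_{34}/N_1)$ such solutions, and $g_{34}$ is then determined by \eqref{b2}. The mean value of $d$ over the initial choices is $O((UG)^\eps)$, by the divisor bound and the estimate $\sum_{y\le Y,\,y'\le Y'}(y,y')\ll YY'\log2Y$. After renaming $\eps$, the total is
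\begin{equation}\label{c2}
\ll(UG)^\eps\Big(UG_{14}G_{23}+\frac{UG}{N_0}\Big).
\end{equation}

If $G^{2/3}\ge N_0$, relabel so that $G_{14}G_{23}\le G^{1/3}$, and use \eqref{c2}. Otherwise relabel so that $G_{34}\ge G^{1/6}$. Since $N_1N_2N_3N_4=UG^2$, we then have
\[
\frac{N_1N_2}{G_{34}^2}\le\frac{UG^{5/3}}{N_3N_4}\le\frac{UG}{N_0},
\]
and we use \eqref{c1}.
\end{proof}

\begin{lemma}
For $2\le n\le k$ we have $T_n\lesssim h^{\theta_n}$.
\end{lemma}

\begin{proof}
The cases $n=2,3$ are in Lemma 3. Let $n=4$. By Lemma 1 we need only consider tame tuples. Represent the $\alpha_i$ by real numbers $a_i/r_i\in(-1/2,1/2]$. If their sum is a nonzero integer, then two of them have modulus at least $1/6$, and the tuple is $6$-mergeable. If some $g_I\ge h$, the tuple is $1$-mergeable. By \eqref{merge}, these two cases contribute $\lesssim T_3\lesssim h$.

For the remaining tuples, $\sum a_i/r_i=0$ and $r\le h^{11}$. Put $y_i=g_{\{j,l,m\}}$, $t=g_{\{1,2,3,4\}}$ and $u_i=a_iy_i$. The integers $n_i=ra_i/r_i=u_ig_{jl}g_{jm}g_{lm}$ satisfy the conditions of Lemma 5. Restrict $|a_i|$, $y_i$, $t$ and $g_{ij}$ to dyadic ranges with left endpoints $X_i$, $Y_i$, $t_0$ and $G_{ij}$. There are $\lesssim1$ such classes. Take $U_i=X_iY_i$, and choose $i$ with $N_i=N_0$. Each $u_j$ arises from $\lesssim1$ pairs $(a_j,y_j)$, so the class contains $\lesssim t_0UG/N_i$ tuples. For any member of the class,
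\[
t_0UG\asymp rX_1X_2X_3X_4,\qquad N_i\asymp rX_i/r_i.
\]
Thus the number of tuples is $\lesssim r_iX_jX_lX_m$. Now $W(\alpha_i)\le h/r_i$, while $W(\alpha_j)\le1/|a_j|$, and likewise for $l$ and $m$. So the class has weight $\lesssim h$, and $T_4\lesssim h$.

Lemma 3 now gives $T_5\lesssim h^{3/2}$. For $n\ge6$, a tuple with some $\ell_{ij}>h^x$ is $h^{1-x}$-mergeable. By \eqref{merge} and Lemmas 1 and 4,
\[
T_n\lesssim h^{1-x}T_{n-1}+h^{n(2+x)/8}\qquad(0\le x\le1).
\]
For $n=6$ take $x=4/7$, which makes both exponents $27/14$. For $n\ge7$ take $x=2/3$ and use induction.
\end{proof}

We can now estimate the cumulants. Still assuming \eqref{smooth}, we show that
\begin{equation}\label{Kn}
K_n(q;h)\lesssim h^{\theta_n}\qquad(2\le n\le k).
\end{equation}
Write $e(y)=e^{2\pi iy}$. The expansion of the indicator of $(v,q)=1$ in Ramanujan sums gives
\[
\lambda\cN(v)-h=\sum_{\alpha\in\cA}\frac{\mu(r(\alpha))}{\phi(r(\alpha))}\Big(\sum_{d=1}^he(d\alpha)\Big)e(v\alpha).
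\]
The coefficient of $e(v\alpha)$ has modulus at most $\lambda W(\alpha)\lesssim W(\alpha)$. In particular $K_2\lesssim T_2$, so we may suppose that $n\ge3$.

Cumulants are multilinear, and for $v$ uniform modulo $q$ the joint cumulant of $e(v\alpha_1),\dots,e(v\alpha_n)$ is
\[
\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\mathbf 1_{\alpha_B=0}.
\]
This is bounded, and vanishes unless the tuple is balanced. It also vanishes if there is a nonempty proper subset $B$ of the indices such that $\alpha_S=0$ always implies $\alpha_{S\cap B}=0$. Indeed in that case $\mathbf 1_{\alpha_S=0}=\mathbf 1_{\alpha_{S\cap B}=0}\mathbf 1_{\alpha_{S\setminus B}=0}$ for all $S$, so the mixed moments are those of two independent families. It therefore suffices to bound the weight of the tame balanced tuples with the following property:
\begin{equation}\label{link}
\text{for each nonempty proper $B$ there is an $S$ with $\alpha_S=0$ and $\alpha_{S\cap B}\ne0$.}
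\end{equation}

Every balanced tuple splits into irreducible blocks of size at least $2$. Since $\theta_j\le j/2$, Lemma 6 shows that all the balanced $2m$-tuples have total weight $\lesssim h^m$ when $2m\le k$. Hence, uniformly for $\eta\in\mathbb R/\mathbb Z$,
\begin{equation}\label{sup}
\sum_{\beta_1+\dots+\beta_m=\eta}\ \prod_iW(\beta_i)^2\le\Bigg(\sum_{\eta'}\Big(\sum_{\beta_1+\dots+\beta_m=\eta'}\ \prod_iW(\beta_i)\Big)^2\Bigg)^{1/2}\lesssim h^{m/2}.
\end{equation}
Here we used $W\le1$ and $W(-\beta)=W(\beta)$.

Fix a partition of the indices into irreducible blocks. Suppose that $m$ of the blocks are pairs, say $(\beta_1,-\beta_1),\dots,(\beta_m,-\beta_m)$, and fix the entries of all the larger blocks. Applying \eqref{link} to the $a$th pair gives a relation
\[
\sum_{i=1}^me_{ai}\beta_i=\eta_a,\qquad e_{ai}\in\{0,\pm1\},\quad e_{aa}\ne0,
\]
where $\eta_a$ is a sum of entries of the larger blocks. There are $O(1)$ possible systems of such relations, and we fix one. Let $J_a$ be the set of $i$ for which $\beta_i$ occurs in the $a$th relation but in no earlier one. The sets $J_a$ partition $\{1,\dots,m\}$. We sum over the variables of $J_m$, then over those of $J_{m-1}$, and so on, applying \eqref{sup} to each nonempty set. The pairs then contribute $\lesssim h^{m/2}$. By Lemma 6, the tuples with the given partition have weight
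\[
\lesssim h^{m/2+\sum_{|B|\ge3}\theta_{|B|}}.
\]
For $n\ge7$ the exponent is at most $n/3$, because $\theta_j\le j/3$ for $j\ge3$. For $3\le n\le6$ it is at most $\theta_n$ by inspection, except when $n=6$ and there are two blocks of size $3$.

In that case \eqref{link} shows that some entry $\alpha_j$ of the second block is $\pm$ an entry of the first. Given the first block, there are thus $O(1)$ choices for $\alpha_j$, and by the first assertion of Lemma 2 the other two entries contribute $\lesssim1$. The weight is therefore $\lesssim T_3\lesssim h$. This proves \eqref{Kn}.

It remains to remove \eqref{smooth}. For any set $\cP$ of primes, define $\fS^\cP$, $R_j^\cP$ and $C_j^\cP$ by restricting the product in \eqref{HL} to $p\in\cP$. Put
\[
\Phi^\cP(z)=\sum_{\cD\subseteq\{1,\dots,h\}}\fS^\cP(\cD)z^{|\cD|},\qquad u=\frac z{1+z}.
\]
Since $\fS^\cP(\cD)=\sum_{\mathcal I\subseteq\cD}\fS_0^\cP(\mathcal I)$, we have $\Phi^\cP(z)=(1+z)^h\sum_jR_j^\cP u^j/j!$. That is,
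\begin{equation}\label{logPhi}
\log\Phi^\cP(z)=h\log(1+z)+\sum_{j\ge2}C_j^\cP\frac{u^j}{j!}.
\end{equation}
For a parameter $L$, define $\kappa_n^\cP(L)$ by
\begin{equation}\label{kappa}
e^{-ht}\,\Phi^\cP\Big(\frac{e^{Lt}-1}L\Big)=\exp\sum_{n\ge1}\kappa_n^\cP(L)\frac{t^n}{n!}.
\end{equation}
When $z=(e^{Lt}-1)/L$, the coefficient of $t^n$ in $z^j$ is a constant multiple of $L^{n-j}$. So \eqref{logPhi} gives $\kappa_1^\cP=0$ and
\begin{equation}\label{tri}
\kappa_n^\cP(L)=hP_{n,1}(L)+\sum_{j=2}^nP_{n,j}(L)\,C_j^\cP\qquad(n\ge2),
\end{equation}
where $P_{n,j}$ is a polynomial of degree at most $n-j$ depending only on $n$ and $j$. Moreover $P_{n,1}$ has leading term $L^{n-1}$, and $P_{n,n}=1$.

If $\cP$ is the set of primes dividing $q$, then $\lambda^{-|\cD|}\fS^\cP(\cD)$ is the proportion of $v$ modulo $q$ for which every $v+d$ with $d\in\cD$ is coprime to $q$. Hence $\Phi^\cP(z)=q^{-1}\sum_v(1+\lambda z)^{\cN(v)}$, and \eqref{kappa} gives
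\begin{equation}\label{Kk}
K_n(q;h)=\kappa_n^\cP(\lambda).
\end{equation}
The $\theta_n$ are nondecreasing. So if all the primes in $\cP$ are at most $h^{k+1}$, then \eqref{Kn}, \eqref{tri}, \eqref{Kk} and induction on $n$ give
\begin{equation}\label{CP}
C_n^\cP\ll h^{\theta_n+\eps}\qquad(2\le n\le k).
\end{equation}

Now let $\cP$ be arbitrary, and let $\cP'$ consist of its members up to $h^{k+1}$. For $\cD\subseteq\{1,\dots,h\}$ with $|\cD|\le k$, each $p>h^{k+1}$ contributes a factor $1+O(p^{-2})$ to $\fS^\cP(\cD)$. Thus for $j\le k$ the coefficient of $z^j$ in $\Phi^{\cP'}$ is $O((h\log h)^j)$, and it is multiplied by $1+O(h^{-k-1})$ when $\cP'$ is replaced by $\cP$. The first $k$ coefficients of the logarithm therefore change by $O((h\log h)^kh^{-k-1})=O(1)$. By \eqref{logPhi}, $C_n^\cP=C_n^{\cP'}+O(1)$ for $n\le k$. So \eqref{CP} holds uniformly for all sets of primes. Returning to \eqref{tri} and \eqref{Kk}, we obtain $K_k(q;h)\ll h^{\theta_k+\eps}\lambda^{k-1}$ for every $q$.

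Finally we apply \eqref{part}, in which singleton blocks contribute nothing. Call $j/2-\theta_j$ the \emph{deficit} of a block of size $j$. The deficits for $j=2,3,4,5,6$ are
\begin{equation}\label{deficit}
0,\quad\frac12,\quad1,\quad1,\quad\frac{15}{14},
\end{equation}
and for $j\ge7$ the deficit is $j/6$. A partition with total deficit $\delta$ contributes $O(h^{k/2-\delta+\eps}\lambda^{k-1})$. The only partitions with $\delta<1$ are the $\mu_k$ partitions into pairs and the $\mu_k^*$ partitions into pairs and one triple. This gives \eqref{T1}. \qed

\section{Proof of Theorem 2}

The bound for $C_k(h)$ is \eqref{CP} with $\cP$ the set of all primes. In \eqref{part}, a partition with total deficit $\delta$ now contributes $O(h^{k/2-\delta+\eps})$. This gives \eqref{T2} as before. It also gives \eqref{T2J}, since a block of size at least $J\ge7$ has deficit at least $J/6$.

Let $k\ge4$ be even. The number of blocks of odd size is then even. By \eqref{deficit}, a partition with $0<\delta<15/14$ consists of pairs together with either one block of size $4$ or two blocks of size $3$. There are $\binom k4\mu_{k-4}$ of the first kind and $\frac{k-4}3\binom k4\mu_{k-4}$ of the second. Since $R_2\sim-h\log h$ by \eqref{MS}, for large $h$ we have
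\[
R_k-\mu_kR_2^{k/2}=\binom k4\mu_{k-4}R_2^{k/2-2}\Big(C_4+\frac{k-4}3\,\frac{R_3^2}{R_2}\Big)+O\big(h^{k/2-15/14+\eps}\big).
\]
If the left side is $o(h^{k/2-1}(\log h)^{k/2+1})$, then the expression in parentheses is $o(h(\log h)^3)$. If this happened for two values of $k$, subtraction would give $R_3^2/R_2=o(h(\log h)^3)$, contrary to \eqref{R3}. This completes the proof of Theorem 2. \qed

\medskip
To deduce Corollary 1, define $E(x)$ by
\[
\sum_{m\le x}(x-m)\fS(\{0,m\})=\tfrac12x^2-\tfrac12x\log x+\tfrac12(A-1)x+E(x).
\]
Then $\Delta(h)=2E(h)$. Vaughan \cite{Va} proved that
\[
E(x)\ll x^{1/2}\exp\big(-c_1(\log x)^{3/5}(\log\log x)^{-1/5}\big)
\]
for some $c_1>0$, and that $E(x)\ll x^{5/12+\eps}$ on the Riemann Hypothesis. Goldston \& Suriajaya \cite{GS} proved that $E(x)=\Omega_\pm(x^{1/4})$. This remains true along the integers, since the estimate $\sum_{m\le x}\fS(\{0,m\})=x+O(\log x)$ (see \cite{FG}) shows that $E(x)-E(\lfloor x\rfloor)\ll\log x$.

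Insert $R_2=-h\log h+Ah+\Delta(h)$ in \eqref{T2} and expand by the binomial theorem. As $\Delta(h)\ll h^{1/2}$, the terms of degree at least $2$ in $\Delta$ are $O(h^{k/2-1+\eps})$. This proves the formula in the corollary, and the remaining assertions follow from the results just quoted.

\section{Proof of Theorem 3}

Let $\Phi$ and $\kappa_n(L)$ be as in \eqref{kappa}, with $h=H$ and $\cP$ the set of all primes. Expanding \eqref{logPhi} to order $t^3$ shows that $\kappa_2$ and $\kappa_3$ are given by \eqref{k23}. Put $\cL=\log N$. Implied constants may now depend on $K$.

Let $\cD\subseteq\{1,\dots,H\}$ be nonempty, and let $m_d\ge1$ be integers with $\sum_{d\in\cD}m_d=j\le K$. We claim that
\begin{equation}\label{powers}
\sum_{n=1}^N\prod_{d\in\cD}\Lambda(n+d)^{m_d}=\fS(\cD)\int_1^N(\log x)^{j-|\cD|}\,dx+O(N^{1/2+\eps}).
\end{equation}
To see this, replace each $\Lambda(n+d)^{m_d}$ by $\Lambda(n+d)(\log n)^{m_d-1}$. The $n$ for which some $n+d$ is a proper prime power cause an error $O(N^{1/2+\eps})$. Since $\log(n+d)=\log n+O(H/n)$, the other $n$ cause an error $O(HN^\eps)$, which is acceptable because $H\le N^{1/2}$. Partial summation and \eqref{hyp} now give \eqref{powers}.

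We have
\[
\exp\big(t(\psi(n+H)-\psi(n))\big)=\sum_{\cD\subseteq\{1,\dots,H\}}\ \prod_{d\in\cD}\big(e^{t\Lambda(n+d)}-1\big).
\]
The coefficient of $t^j$ is a combination, with bounded coefficients, of $O(H^j)$ products of the kind in \eqref{powers}. On summing over $n$, it therefore becomes the coefficient of $t^j$ in
\[
\int_1^N\Phi\Big(\frac{e^{t\log x}-1}{\log x}\Big)\,dx,
\]
up to an error $O(H^jN^{1/2+\eps})$. We multiply by $e^{-Ht}$ and extract the coefficient of $t^K$. By \eqref{kappa} and \eqref{part},
\begin{equation}\label{MK}
M_K(N;H)=\int_1^N\sum_\pi\prod_{B\in\pi}\kappa_{|B|}(\log x)\,dx+O(H^KN^{1/2+\eps}),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,K\}$ without singletons.

Let $0\le L\le\cL$, and put $\widetilde\kappa_n=\kappa_n(L)/(H\cL)^{n/2}$ and $\delta=(\cL+H^\eps)/H$. We may take $\eps<1$, so that $\delta\ll1$. Since $R_2(H)\ll H\log H$, we have $\widetilde\kappa_2\ll1$. For $n\ge3$, \eqref{tri} and Theorem 2 give
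\[
\widetilde\kappa_n\ll\Big(\frac\cL H\Big)^{n/2-1}+\sum_{j=2}^nH^{\theta_j-j/2+\eps}\cL^{-j/2}\Big(\frac\cL H\Big)^{(n-j)/2}.
\]
Recall that $\cL\le H$, and that $\theta_j\le j/2-1$ for $j\ge4$. After adjusting $\eps$, we obtain
\begin{equation}\label{norm}
\widetilde\kappa_3\ll\delta^{1/2},\qquad\widetilde\kappa_n\ll(\cL/H)^{n/2-1}+H^{-1+\eps}\ll\delta\quad(n\ge4).
\end{equation}
So each partition with a block of size at least $4$, or with two blocks of size $3$, contributes $O(N(H\cL)^{K/2}\delta)$ to \eqref{MK}. The remaining partitions give the main term of Theorem 3. \qed

\medskip
The same argument shows that the term $\cL/H$ is really present. Let $K\ge4$ be even, and suppose that $H/\cL\to\infty$ and $H\le\cL^{O(1)}$. Then $\kappa_n(L)=HL^{n-1}+o(H\cL^{n-1})$ for $n=2,3,4$, by \eqref{tri}. By \eqref{norm}, among the partitions omitted from the main term only the two kinds singled out in \S2 are significant. Hence, on the hypothesis \eqref{hyp},
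\[
M_K(N;H)-\mu_K\int_1^N\kappa_2(\log x)^{K/2}\,dx\sim\frac{K-1}3\binom K4\mu_{K-4}\,N(H\cL)^{K/2}\,\frac\cL H.
\]

\section{Remarks on the conjecture}

Nothing in this section is used in the proofs. The factor contributed by step $j$ in Lemma 4 has two terms. The first is what one would obtain if the fractions were equidistributed, and the second accounts for the candidates nearest to $0$. If the fractions were equidistributed subject only to their sum being zero, then $T_n$ would be about $h\,(\log h)^{O(1)}$ for every $n$, as it is for the corresponding integral
\[
\int_{(\mathbb R/\mathbb Z)^{n-1}}F(\alpha_1)\cdots F(\alpha_{n-1})F(\alpha_1+\dots+\alpha_{n-1})\,d\alpha_1\cdots d\alpha_{n-1}.
\]
This is the heuristic reason for Conjecture 1.

To prove that $T_n\ll h^{1+\eps}$ one would have to solve a Diophantine problem. Take $q$ to be the product of the primes up to $h$. Then $W(1/x)=1$ for every squarefree $x$ with $2\le|x|\le h$. So $T_n$ is at least the number of solutions of
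\[
\frac1{x_1}+\dots+\frac1{x_n}=0,\qquad n<|x_i|\le h,\quad x_i\text{ squarefree},
\]
with no vanishing proper subsum. Lemma 6 bounds this number by $O(h^{\theta_n+\eps})$. For $n=4$ the equation defines Cayley's cubic surface, and the exponent $1$ is that of \cite{HB2}. For $n\ge5$ we know of no method that reaches this exponent. When every $g_{ij}$ is about $h^{1/(n-1)}$ and the other $g_I$ are $1$, the exponent in \eqref{order} is at least $n/4$ whatever order is chosen. A better choice of order therefore cannot prove the conjecture.

\begin{thebibliography}{99}

\bibitem{ABW} E. Ackerman, O. Ben-Zwi and G. Wolfovitz, \emph{Combinatorial model and bounds for target set selection}, Theoret. Comput. Sci. \textbf{411} (2010), 4017--4022.

\bibitem{BK} T. F. Bloom and V. Kuperberg, \emph{Odd moments and adding fractions}, Proc. London Math. Soc. \textbf{131} (2025), e70068.

\bibitem{dlB} R. de la Bret\`eche, \emph{R\'epartition conjointe de trois nombres premiers et applications}, arXiv:2410.02480.

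\bibitem{Cr} H. Cram\'er, \emph{On the order of magnitude of the difference between consecutive prime numbers}, Acta Arith. \textbf{2} (1936), 23--46.

\bibitem{FG} J. B. Friedlander and D. A. Goldston, \emph{Some singular series averages and the distribution of Goldbach numbers in short intervals}, Illinois J. Math. \textbf{39} (1995), 158--180.

\bibitem{Ga} P. X. Gallagher, \emph{On the distribution of primes in short intervals}, Mathematika \textbf{23} (1976), 4--9.

\bibitem{GS} D. A. Goldston and A. I. Suriajaya, \emph{The error term in the Ces\`aro mean of the prime pair singular series}, J. Number Theory \textbf{227} (2021), 144--157.

\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Some problems of `Partitio numerorum'; III}, Acta Math. \textbf{44} (1923), 1--70.

\bibitem{HB1} D. R. Heath-Brown, \emph{Diophantine approximation with square-free numbers}, Math. Z. \textbf{187} (1984), 335--344.

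\bibitem{HB2} D. R. Heath-Brown, \emph{The density of rational points on Cayley's cubic surface}, arXiv:math/0210333.

\bibitem{Ku} V. Kuperberg, \emph{Odd moments in the distribution of primes}, Algebra Number Theory \textbf{19} (2025), 617--666.

\bibitem{MS} H. L. Montgomery and K. Soundararajan, \emph{Primes in short intervals}, Comm. Math. Phys. \textbf{252} (2004), 589--617.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. \textbf{123} (1986), 311--333.

\bibitem{Re} D. Reichman, \emph{Influence is a matter of degree: new algorithms for activation problems}, arXiv:1009.3619.

\bibitem{Va} R. C. Vaughan, \emph{On a variance associated with the distribution of primes in arithmetic progressions}, Proc. London Math. Soc. \textbf{82} (2001), 533--553.

\end{thebibliography}

\end{document}
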